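# Microscopic derivation of Rayleigh sound attenuation reveals an exact relation to fluctuations of relaxed elastic constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Long-wavelength sound in a disordered harmonic solid is expected to decay at a rate proportional to $k^4$. Existing microscopic expressions for this rate rely on uncontrolled approximations or on weak disorder. Here we treat three-dimensional solids that are uniformly stable and have finite-range disorder, with no restriction on the stiffness contrast. We prove that a plane wave is damped exponentially on the time scale $k^{-4}$. The coefficient of $k^4$ is an explicit angular average of the sample-to-sample covariance of the relaxed elastic constants. It includes non-affine effects to all orders and requires no vibrational modes. For these solids the result fixes the prefactor left open by fluctuating elasticity theory. It also shows that an approximation in the microscopic formula of Szamel and Flenner changes the $k^4$ coefficient.

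## I. Introduction

A plane wave is not a normal mode of a disordered solid, so it loses coherence even when the dynamics is harmonic. Experiments and simulations indicate that in three dimensions the damping coefficient follows the Rayleigh law, $\Gamma\propto k^4$, at small wavevectors $k$ [1–3]. Fluctuating elasticity theory reproduces this law [4], as do diagrammatic and self-consistent treatments of random matrix models [5–7]. The prefactor is harder to obtain. One microscopic version of fluctuating elasticity theory misses it by about two orders of magnitude [8].

Three lines of work come closest to determining it.

First, Szamel and Flenner [9] expressed $\Gamma$ through the eigenvectors of the Hessian and showed that non-affine forces give the dominant contribution. Their theory agrees very well with simulations [9–11]. However, its derivation neglects the wavevector dependence of a propagator and locates the poles perturbatively. The $k^4$ law is then observed numerically. It follows analytically only if the eigenvectors are replaced by plane waves, which gives an inaccurate prefactor.

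Second, Kapteijns *et al.* [12] found that in two-dimensional glasses the damping is proportional to the sample-to-sample variance of the shear modulus. Szamel and Flenner extended this observation to three dimensions [11]. They fitted the proportionality constant and called for a derivation from first principles.

Finally, there are rigorous results in neighboring regimes. Lukkarinen and Spohn derived a kinetic equation for lattice waves in the limit of weak mass disorder [13]. Long-time homogenization allows strong disorder, but it describes times before the wave is appreciably damped [14]. Homogenization has also been used to describe scattering by a bounded random body [15].

Our goal is to follow the wave through its decay at fixed disorder strength. For a wave with direction $\mathbf n$, polarization $\mathbf e$ and speed $v$ we will find

$$
\Gamma(k)=\frac{v^2k^4}{16\pi^2}\sum_{j=1}^3\int_{S^2}\frac{d\hat{\mathbf q}}{v_j(\hat{\mathbf q})^5}\,
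\lim_{N\to\infty}N\,\mathrm{Var}\!\left[(\mathbf e\otimes\mathbf n)\cdot A^{(N)}\big(\mathbf e_j(\hat{\mathbf q})\otimes\hat{\mathbf q}\big)\right]. \tag{1}
$$

Here $A^{(N)}$ is the tensor of relaxed wave propagation coefficients of a periodic sample of $N$ particles at unit density. The speeds and polarizations of the three acoustic branches are $v_j$ and $\mathbf e_j$.

In Sec. II we specify the class of solids and derive the damping law. The central step is an exact transformation of the strongly disordered problem into a weakly disordered one. In Sec. III we identify the scattering strength with the covariance of the elastic constants. In Sec. IV we compare the result with earlier formulas, and in Sec. V we discuss its scope. The estimates used in the derivation are proved in the Appendices.

## II. Exact analysis of long-wavelength sound

### A. Model and static response

We consider particles of unit mass, labeled by $x\in\mathbb Z^3$, with equilibrium positions $\mathbf R_x$. Their displacements obey

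$$
\partial_t^2u=-Hu,\qquad H=D^\dagger aD,\qquad (Du)(x)=\big(u(x+b)-u(x)\big)_{b\in\mathcal B}. \tag{2}
$$

The finite set $\mathcal B\subset\mathbb Z^3$ contains the three coordinate vectors, and $a(x)$ is a real symmetric matrix. The Hessian of a finite-range pair potential has this form, including its prestress terms. We make two assumptions.

*(i) Finite-range disorder.* There are independent, identically distributed variables $\zeta_x$ such that $a(x)$ and $\mathbf R_x-x$ are fixed bounded measurable functions of $(\zeta_{x+y})_{|y|\le r_0}$.

*(ii) Uniform stability.* There is $c_0>0$ such that, for every $\zeta$ and every finitely supported $u$,

$$
(u,Hu)\ge c_0\|Du\|_2^2. \tag{3}
$$

Individual matrices $a(x)$ need not be positive. An example is a cubic network of nearest- and next-nearest-neighbor central springs, with independent stiffnesses between any two positive bounds. One may displace its nodes slightly and add further random springs of bounded length and stiffness.

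As in Ref. [9], we start from rest with $u_x(0)=\mathbf e\,e^{ik\mathbf n\cdot\mathbf R_x}$, and we let $C(t)$ be the spatial average of $u_x(0)^\dagger u_x(t)$. The solid is infinite. By the ergodic theorem, $C(t)$ almost surely equals its disorder average. We denote this average by $\mathbb E$ or by a bar.

We regard a displacement gradient $\gamma$ as a nine-component vector. It produces affine bond displacements $\hat\gamma=(\gamma b)_{b\in\mathcal B}$. Let $\mathcal P$ be the mean-square closure of the fields $D\phi$ with $\phi$ stationary and square integrable.

Inequality (3) extends to periodic fields and, in mean square, to stationary fields multiplied by a plane wave. To see this, cut the field off outside a large box and divide by the volume. The Lax–Milgram lemma therefore gives a unique field $\Psi\gamma\in\hat\gamma+\mathcal P$ with $D^\dagger a\Psi\gamma=0$. It describes the bond displacements after non-affine relaxation. We define

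$$
A=\mathbb E(\Psi^Ta\Psi),\qquad h(\mathbf q)=\iota_{\mathbf q}^TA\,\iota_{\mathbf q},\qquad \iota_{\mathbf q}\mathbf e=\mathbf e\otimes\mathbf q. \tag{4}
$$

The tensor $A$ is the Born term minus the usual non-affine correction [16]. We have $h(\mathbf q)\ge c_0q^2$ (Appendix A). The eigenvalues of $h(\mathbf q)$ are $v_j(\hat{\mathbf q})^2q^2$, with real orthonormal eigenvectors $\mathbf e_j(\hat{\mathbf q})$.

A superscript $s$ means that $\zeta_s$ has been replaced by an independent copy. We order the sites lexicographically and write $\mathbb E_s$ for the average conditional on $(\zeta_x)_{x\le s}$. We then define

$$
Z_s=\sum_x\Psi(x)^T\,[a(x)-a^s(x)]\,\Psi^s(x),\qquad \hat Z_s=\mathbb E_sZ_s,\qquad Q[X]=\mathbb E(\hat Z_0X\hat Z_0). \tag{5}
$$

The sum has finitely many terms. The $9\times9$ matrix $Z_s$ is real and symmetric, and all its moments are finite (Appendices A and E).

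### B. Reduction to weak disorder

We set $\varepsilon=k$ and measure lengths and times in units of $1/k$. The lattice becomes $\varepsilon\mathbb Z^3$, and $D$ and $H$ now stand for $D/\varepsilon$ and $H/\varepsilon^2$. Spatial norms $\|\cdot\|_p$ and operator kernels refer to the measure $\int dx=\varepsilon^3\sum_x$. We write $[X]_p=(\mathbb E|X|^p)^{1/p}$ and $\langle x\rangle=1+|x|$. For matrices, Re and Im denote the Hermitian parts, $X=\mathrm{Re}\,X+i\,\mathrm{Im}\,X$.

Fix a compact interval $I\subset(0,\infty)$ with all $v_j(\hat{\mathbf q})^2$ in its interior. Put $\mu=\max I+2$, and choose $q_c\ge2$ with $c_0q_c^2\ge2\pi^2\mu$. Let $\chi$ be a smooth radial Fourier multiplier with $0\le\chi\le1$, equal to one for $q\le q_c$ and to zero for $q\ge2q_c$. For $z=E+i\eta$ with $E\in I$ we define

$$
L=H+\mu\chi^2-z,\qquad T=\mu\chi L^{-1}\chi. \tag{6}
$$

The added term pins the long waves. Indeed, Eq. (3) gives $\mathrm{Re}(u,Lu)\ge c(\|u\|_2^2+\|Du\|_2^2)$ with $c>0$ independent of $\varepsilon$. Thus $T$ is the response of a nonresonant elastic problem. It still determines the resolvent $G=(H-z)^{-1}$, because $G=L^{-1}+\mu L^{-1}\chi^2G$ implies

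$$
\mathcal G\equiv(1-T)^{-1}=1+F,\qquad F=\mu\chi G\chi. \tag{7}
$$

The homogeneous medium with dynamical matrix $h$ has the corresponding symbols

$$
u_0=\chi\,(h+\mu\chi^2-z)^{-1},\qquad T_0=\mu\chi u_0,\qquad U_0=i\,\iota_{\mathbf q}u_0 .
$$

We denote the rapidly decaying kernel of $U_0$ by $U_0(x)$.

We need three facts. They hold as $\varepsilon\to0$, uniformly for $E\in I$ and $\varepsilon^3\le\eta\le1$.

First, $T$ is weakly disordered. For all $p$ and $m$,

$$
\Big[(T-T^s)(x,y)+\mu\varepsilon^3U_0(s-x)^TZ_sU_0(s-y)\Big]_p\le o(\varepsilon^3)\,\langle x-s\rangle^{-m}\langle y-s\rangle^{-m}. \tag{8}
$$

Moreover, the symbol $\bar T(\mathbf q,z)$ converges to $T_0(\mathbf q,z)$ with all derivatives in $\mathbf q$ and $z$, also for real $z$. This is proved in Appendix A.

Second, the local propagator is self-averaging down to the scale of the damping. For all $p$,

$$
\sup_{x,y}\big[F(x,y)-\bar F(x,y)\big]_p\le C_p\,\varepsilon^{1/9}. \tag{9}
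$$

This is proved in Appendices B and C.

Third, the averaged propagator obeys a Dyson equation,

$$
\big[1-\bar T(\mathbf q,z)-\varepsilon^3\Sigma(\mathbf q,z)\big]\,\bar{\mathcal G}(\mathbf q,z)=1+o(1), \tag{10}
$$

where

$$
\Sigma=\mu\,u_0\,\iota_{\mathbf q}^TQ[K]\,\iota_{\mathbf q}u_0,\qquad
K(z)=\int\!\frac{d^3q}{(2\pi)^3}\,\iota_{\mathbf q}\big[(h-z)^{-1}-(h+\mu\chi^2-z)^{-1}\big]\iota_{\mathbf q}^T. \tag{11}
$$

This is derived from Eqs. (8) and (9) in Appendix D.

Diagonalizing $h$ along each ray and using the Plemelj formula shows that $K$ is continuous up to the real axis, with

$$
\mathrm{Im}\,K(v^2+i0)=\frac{v^3}{16\pi^2}\sum_j\int_{S^2}\frac{d\hat{\mathbf q}}{v_j^5}\,(\mathbf e_j\otimes\hat{\mathbf q})(\mathbf e_j\otimes\hat{\mathbf q})^T. \tag{12}
$$

### C. Time dependence

Let $v^2$ be an eigenvalue of $h(\mathbf n)$, and let $\Pi$ project on its eigenspace. We allow degeneracy, since it occurs for transverse waves.

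The matrix $B(z)=1-\bar T(\mathbf n,z)$ is Hermitian for real $z$ and converges to $B_0(z)=1-\mu(h(\mathbf n)+\mu-z)^{-1}$. The derivative $B_0'(v^2)$ is negative definite and equals $-1/\mu$ on the range of $\Pi$. Hence $B$ has $\mathrm{rank}\,\Pi$ real zeros $E_i\to v^2$, counted with multiplicity. Their unit null vectors $\mathbf f_i$ approach the range of $\Pi$. For $E_i\ne E_j$,

$$
0=\mathbf f_i^\dagger\frac{B(E_i)-B(E_j)}{E_i-E_j}\mathbf f_j=-\frac{\mathbf f_i^\dagger\mathbf f_j}{\mu}+o(1).
$$

For equal zeros we choose orthogonal null vectors. The range of $\Pi$ therefore has an orthonormal basis $\tilde{\mathbf f}_i=\mathbf f_i+o(1)$. On this range we define

$$
\Omega_0=\sum_i\sqrt{E_i}\,\tilde{\mathbf f}_i\tilde{\mathbf f}_i^\dagger,\qquad
\sigma=\frac1{2v}\Pi\,\iota_{\mathbf n}^TQ[K(v^2+i0)]\,\iota_{\mathbf n}\Pi .
$$

Equation (12) gives $\mathrm{Im}\,\sigma\ge0$.

Let $\nu$ be the averaged $3\times3$ spectral measure of $\sqrt H$ at wavevector $\mathbf n$. Take $\omega=\omega'+i\varepsilon^3/v$, with $\omega'$ within $M\varepsilon^3$ of some $\sqrt{E_i}$ and $M$ fixed. Then Eq. (10) applies at $z=\omega^2$. Define

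$$
X=\varepsilon^3\,\Pi\int\frac{\nu(d\xi)}{\xi-\omega}\,\Pi=2\omega\varepsilon^3\,\Pi\bar G(\mathbf n,z)\Pi+O(\varepsilon^3).
$$

The matrix $\varepsilon^3\bar{\mathcal G}$ is bounded, and Eq. (10) gives $B_0(v^2)\varepsilon^3\bar{\mathcal G}\to0$. Thus $\varepsilon^3\bar{\mathcal G}\Pi=\mu X/(2v)+o(1)$. Also,

$$
\mathbf f_i^\dagger B(z)=\mathbf f_i^\dagger[B(z)-B(E_i)]=(\sqrt{E_i}-\omega)\big[2v\tilde{\mathbf f}_i^\dagger/\mu+o(1)\big].
$$

We multiply Eq. (10) on the left by the bounded row vector $\varepsilon^3\mathbf f_i^\dagger/(\sqrt{E_i}-\omega)$ and on the right by $\Pi$. This yields $X=X_0+X_0\sigma X+o(1)$, where $X_0=\varepsilon^3(\Omega_0-\omega)^{-1}$. Since $\mathrm{Im}\,\sigma\ge0$, the inverse of $1-X_0\sigma$ is bounded. Therefore

$$
X=\varepsilon^3(\Omega_0-\varepsilon^3\sigma-\omega)^{-1}+o(1). \tag{13}
$$

Now compare two functions of $\omega'\in\mathbb R$,

$$
\frac{\mathrm{Im}\,X}{\pi\varepsilon^3}\qquad\text{and}\qquad\frac1\pi\mathrm{Im}\,(\Omega_0-\varepsilon^3\sigma-\omega)^{-1}.
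$$

Both are nonnegative matrix densities with total mass $\Pi$. By Eq. (13), their $L^1$ distance on the windows $|\omega'-\sqrt{E_i}|\le M\varepsilon^3$ tends to zero. The second has mass $O(1/M)$ outside these windows, so the first has mass $O(1/M)+o(1)$ there. Since $M$ is arbitrary, their $L^1$ distance on the whole line tends to zero.

Their Fourier transforms therefore differ by $o(1)$, uniformly in the rescaled time $\tau$. For $\tau\ge0$ these transforms are

$$
e^{-\varepsilon^3\tau/v}\,\Pi\!\int e^{-i\xi\tau}\nu(d\xi)\,\Pi\qquad\text{and}\qquad e^{-\varepsilon^3\tau/v}\,e^{-i(\Omega_0-\varepsilon^3\sigma)\tau}.
$$

We may cancel the common factor as long as $\varepsilon^3\tau$ stays bounded.

Finally, replacing $\mathbf R_x$ by $x$ in the initial condition changes $C(t)$ by $O(k)$ at all times, because $\cos(t\sqrt H)$ is a contraction in mean square. We return to the original units by setting $\tau=kt$, $\Omega_k=k(\Omega_0-k^3\mathrm{Re}\,\sigma)$ and $\boldsymbol\Gamma=2k^4\,\mathrm{Im}\,\sigma$. This gives our main result.

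**Theorem.** *Assume (i) and (ii). Fix a direction $\mathbf n$ and an eigenvalue $v^2$ of $h(\mathbf n)$. On its eigenspace there are Hermitian matrices $\Omega_k=vk+o(k)$ such that, as $k\to0$,*

$$
C(t)=\mathrm{Re}\;\mathbf e^\dagger\exp\!\big(-i\Omega_kt-\boldsymbol\Gamma t/2\big)\mathbf e+o(1). \tag{14}
$$

*For every $t_0<\infty$, the error is uniform in $0\le t\le t_0k^{-4}$ and in unit vectors $\mathbf e$ of the eigenspace. The real symmetric matrix $\boldsymbol\Gamma$ is given, for real $\mathbf e$, by*

$$
\mathbf e\cdot\boldsymbol\Gamma\mathbf e=\frac{v^2k^4}{16\pi^2}\sum_j\int_{S^2}\frac{d\hat{\mathbf q}}{v_j^5}\;
\mathbb E\Big\{\big[(\mathbf e\otimes\mathbf n)\cdot\hat Z_0(\mathbf e_j\otimes\hat{\mathbf q})\big]^2\Big\}. \tag{15}
$$

If the branch is nondegenerate, or if symmetry makes $\boldsymbol\Gamma$ a scalar $\Gamma$, every eigenvector of $\Omega_k$ gives

$$
C(t)=\cos(\omega_kt)\,e^{-\Gamma t/2}+o(1),\qquad\omega_k=vk+o(k). \tag{16}
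$$

One cannot replace $\omega_k$ by $vk$ here, because dispersion accumulates a large phase over the damping time.

## III. The origin of the prefactor: fluctuations of relaxed elastic constants

To interpret $\hat Z_0$, consider a periodic sample whose variables $\zeta_x$ are independent within a cube of $N$ sites. Its relaxed wave propagation coefficients are defined by

$$
\gamma\cdot A^{(N)}\gamma=\frac1N\min_{\phi\ \mathrm{periodic}}\sum_x(\hat\gamma+D\phi)\cdot a\,(\hat\gamma+D\phi).
$$

Let $\Psi_N\gamma$ be the minimizing field. The forces $a\Psi_N\gamma$ and $a^s\Psi_N^s\gamma$ are both balanced, and $(\Psi_N-\Psi_N^s)\gamma$ is a periodic gradient. Hence $NA^{(N)}=\sum_x\Psi_N^Ta\Psi_N^s$ and $NA^{(N),s}=\sum_x\Psi_N^Ta^s\Psi_N^s$. Subtraction gives

$$
N\big(A^{(N)}-A^{(N),s}\big)=\sum_x\Psi_N^T(a-a^s)\Psi_N^s. \tag{17}
$$

By Appendix E, the right-hand side approaches $Z_s$ in mean square as the distance from $s$ to the boundary of the cube grows. Thus $Z_s$ is the change of the total relaxed stiffness caused by resampling one site.

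The difference $N(A^{(N)}-\mathbb EA^{(N)})$ is the sum of the $N$ orthogonal martingale increments obtained by applying $\mathbb E_s$ to Eq. (17). Their second moments are bounded, and only a vanishing fraction of the sites lie near the boundary. It follows that

$$
\lim_{N\to\infty}N\,\mathrm{Cov}\big(A^{(N)},A^{(N)}\big)=\mathbb E(\hat Z_0\otimes\hat Z_0). \tag{18}
$$

Equations (15) and (18) prove Eq. (1).

For scalar conductance models, the tensor (18) is known to govern static fluctuations in stochastic homogenization [17]. The theorem shows that it also determines the lifetime of sound.

Non-affine relaxation enters $Z_s$ twice. One factor of $\Psi$ converts the strain of the incoming wave into local bond displacements. The other converts the resulting local forces into an outgoing wave.

## IV. Comparison with approximate formulas

Suppose that $A$ is isotropic and that the ensemble has cubic symmetry. Take $\mathbf e$ along $x$ and $\mathbf n$ along $y$, and write

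$$
Q_{\alpha\beta,\alpha'\beta'}=\lim_{N\to\infty}N\,\mathrm{Cov}\big(A^{(N)}_{\alpha\beta xy},A^{(N)}_{\alpha'\beta'xy}\big).
$$

The angular integral in Eq. (1) involves only second and fourth moments of $\hat{\mathbf q}$. With summation over repeated indices, it gives

$$
\Gamma_T=\frac{k^4}{60\pi}\left[\Big(\frac{v_T^2}{v_L^5}+\frac4{v_T^3}\Big)Q_{\alpha\beta,\alpha\beta}
+\Big(\frac{v_T^2}{v_L^5}-\frac1{v_T^3}\Big)\big(Q_{\alpha\alpha,\beta\beta}+Q_{\alpha\beta,\beta\alpha}\big)\right]. \tag{19}
$$

The small-wavevector formula of Ref. [9] is the sum of a non-affine term, called $\Theta$, and a term due to local Born coefficients, called $\Delta$. Equation (19) has exactly the form of the plane-wave approximation to the $\Theta$ term. That approximation therefore becomes exact if correlations of Born coefficients are replaced by covariances of relaxed coefficients and the $\Delta$ term is omitted.

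An example shows that the omission matters. Take $\mathbf R_x=x$, nearest-neighbor bonds, and $a(x)=(1+\lambda\zeta_x)\mathbb 1$, where $\zeta_x$ is bounded, has zero mean and has unit variance. As $\lambda\to0$ we have $\hat Z_0=\lambda\zeta_0\mathbb 1+o(\lambda)$ in mean square. To order $\lambda^2$, Eq. (15) gives

$$
\Gamma=\frac{\lambda^2k^4}{12\pi}.
$$

In second-order perturbation theory, the $\Theta$ term of Ref. [9] equals $\lambda^2k^4/(12\pi)$ and the $\Delta$ term equals $\lambda^2k^4/(4\pi)$. Their sum is four times too large.

The discrepancy comes from replacing the wavevector-dependent Hessian by $H$ in the propagator. This shifts the resonant shell by $\mathbf k$, which is as large as the radius of the shell. In the example, the angular average of $(\mathbf k\cdot\mathbf q)^2$ over $q=k$ becomes that of $(k^2-\mathbf k\cdot\mathbf q)^2$. The $\Delta$ term is subdominant in the glasses studied in Ref. [9], and the formula used in Ref. [11] keeps only $\Theta$. There is thus no conflict with the numerical success of those works.

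Finally, for unstressed central springs $A^{(N)}_{\alpha\beta xy}$ is symmetric in $\alpha\beta$. Equation (19) then implies

$$
\Gamma_T\ge\frac{v_Tk^4}{10\pi}\Big(1+\frac{2v_T^5}{3v_L^5}\Big)\frac{Q_{xy,xy}}{v_T^4}. \tag{20}
$$

The last factor is $N$ times the relative variance of the shear modulus, which is the disorder measure of Refs. [11,12]. Equality holds exactly when the other independent components $A^{(N)}_{\alpha\beta xy}$ have variance $o(1/N)$. In general, proportionality to the shear modulus variance holds along a family of solids if the ratios of the covariances and of the sound speeds stay fixed.

## V. Discussion

For solids satisfying (i) and (ii), the exponential damping, the $k^4$ law and its prefactor all follow from the equations of motion. There is no logarithmic correction. Evaluating the prefactor requires only the static response of finite samples to uniform deformations. No local elastic constants or correlation volume need to be defined.

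The physical picture is close to that of Caroli and Lemaître, who treated small-scale motions as scatterers of long waves [18]. The transformation (6) makes this separation controllable. It sums the strong scattering within one wavelength exactly. What remains has squared coupling of order $k^3$, the inverse number of particles in a cubic wavelength.

We have not proved Eq. (1) for quenched glasses such as those simulated in Ref. [9]. Uniform stability excludes arbitrarily soft quasilocalized modes, which make the statistics of elastic constants anomalous [12]. Finite-range disorder excludes long-range correlations of the frozen stresses. Bounded $\mathbf R_x-x$ suppresses long-wavelength density fluctuations, which would also scatter sound. In addition, the theorem does not say how small $k$ must be. We report no simulations, and a numerical test of Eq. (19) in very stable glasses would be a natural next step.

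## Appendix A: Response of the pinned solid

Constants implied by $\lesssim$ do not depend on $\varepsilon$, $z$ or position. They may depend on the exponents $p$ and $m$. In this Appendix, $z$ may range over any bounded set with $\mathrm{Re}\,z\le\mu-1$.

We use the polynomial Efron–Stein inequality of Paulin, Mackey and Tropp [19] in the following form. If $X$ is a bounded, centered, Hermitian $n_0\times n_0$ matrix function of independent variables, then for even $p$

$$
\big[\|X\|\big]_p\le C_p\,n_0^{1/p}\Big[\big\|\textstyle\sum_s(X-X^s)^2\big\|^{1/2}\Big]_p. \tag{A1}
$$

This follows from their Schatten-norm inequality by Jensen's inequality. Conditioning on finitely many variables extends it to countably many. For non-Hermitian $X$ we apply it to the Hermitian dilation, which involves both orderings of $X-X^s$ and its adjoint.

### 1. Locality

Let $w(x)=(1+|x-x_0|/\rho)^\alpha(1+\beta|x-x_0|)^m$, with $\varepsilon\le\rho\le\infty$ and $0\le\alpha,\beta\le1$. Then

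$$
\Big|\frac{w(x)}{w(y)}-1\Big|\lesssim|x-y|\langle x-y\rangle^m\Big(\beta+\frac{\alpha}{\varepsilon+|x-x_0|}+\frac{\alpha}{\varepsilon+|y-x_0|}\Big).
$$

The operator $D$ has range $O(\varepsilon)$, and the kernel of $\chi^2$ decays rapidly. We also have the three-dimensional Hardy inequality $\|u/(\varepsilon+|x-x_0|)\|_2\lesssim\|Du\|_2$. Hence the form of $wLw^{-1}-L$ is $O(\alpha+\beta)$ relative to the norm $\|u\|_2+\|Du\|_2$.

For sufficiently small $\alpha$ and $\beta$, coercivity survives. To justify the conjugation one first truncates $w$ at a large value. Thus $u=L^{-1}(f+D^\dagger g)$ satisfies

$$
\|wu\|_2+\|wDu\|_2\lesssim\|wf\|_2+\|wg\|_2. \tag{A2}
$$

The same holds for $L^\dagger$. In particular, $|T(x,y)|\lesssim\langle x-y\rangle^{-m}$, so all $\mathbf q$-derivatives of $\bar T$ are bounded.

### 2. Moments of the local strain

Let $U=DL^{-1}\chi$. We show that, for all $p$ and $m$,

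$$
[U(x,y)]_p\lesssim\langle x-y\rangle^{-m}. \tag{A3}
$$

The argument adapts a standard combination of hole filling and concentration from stochastic homogenization [20].

Let $u$ be a column of $L^{-1}\chi$ at $y=0$. Let $\mathcal E_x(\rho)$ be the integral of $|Du|^2$ over the cube of radius $\rho$ about $x$. By (A2) and the Sobolev inequality, $\|\langle x\rangle^mHu\|_6\lesssim1$. We test $Hu$ against $u-c$ multiplied by a squared cutoff, and use Eq. (3). For $C\varepsilon\le\rho\le1$ this gives

$$
\mathcal E_x(\rho)\lesssim\rho^{-2}\|u-c\|^2+\rho^{-1}\|u-c\|\,\|Du\|+\rho^4\langle x\rangle^{-2m}. \tag{A4}
$$

Here $c$ is any constant vector, and the norms are $L^2$ norms between the cubes of radii $\rho$ and $4\rho$.

Put $\rho=R\varepsilon$, and let $Y(x)$ be the average of $Du$ over the cube of radius $\theta\rho$ about $x$. The constants $\theta$ and $R$ will be fixed in that order. Define

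$$
M_0=\sup_x\langle x\rangle^m[Du(x)]_p,\quad
M_1=\sup_x\langle x\rangle^m\big[(\rho^{-3}\mathcal E_x(\rho))^{1/2}\big]_p,\quad
M_2=\sup_x\langle x\rangle^m[Y(x)]_p .
$$

These are finite by (A2).

The Poincaré inequality between the two cubes turns (A4) into $\mathcal E_x(r)\le\kappa\,\mathcal E_x(4r)+Cr^4\langle x\rangle^{-2m}$, with $\kappa<1$. We iterate from $r\sim\varepsilon$ to $r\sim\rho$. After decreasing $\alpha>0$ if necessary, we obtain

$$
M_0\lesssim R^{3/2-\alpha}M_1+C_R. \tag{A5}
$$

Alternatively, we can compare $u$ with its average on the scale $\theta\rho$. For a suitable $c$ this gives $\|u-c\|\lesssim\theta\rho\,\mathcal E_x(5\rho)^{1/2}+\rho\|Y\|$, with the last norm taken on the cube of radius $4\rho$. Then (A4) gives

$$
\mathcal E_x(\rho)\lesssim\theta\,\mathcal E_x(5\rho)+\theta^{-1}\|Y\|^2+\rho^4\langle x\rangle^{-2m}.
$$

Covering the larger cube by cubes of radius $\rho$ and fixing $\theta$ small, we get

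$$
M_1\lesssim M_2+1. \tag{A6}
$$

It remains to bound $M_2$. By stationarity, $\mathbb Eu$ has Fourier support in $q\le2q_c$. It decays rapidly in $L^2$ by (A2), so $|\mathbb EY(x)|\lesssim\langle x\rangle^{-m}$.

Write a component of $Y(x)$ as $(g,Du)$, and let $\psi=(L^\dagger)^{-1}D^\dagger g$. Resampling site $s$ changes this component by $(D\psi,(a-a^s)Du^s)$. With $x_0=x$, Eq. (A2) gives $\|wD\psi\|_2^2\lesssim\rho^{-3}$. Therefore

$$
\sum_s|Y-Y^s|^2\lesssim R^{-3}\sup_{s,\;|x'-s|\le r_0\varepsilon}\frac{|Du^s(x')|^2}{w(x')^2}.
$$

We bound the supremum by an $\ell^p$ sum. The field $u^s$ has the same law as $u$, and $\sum_{x'}(1+|x'-x|/\rho)^{-\alpha p}\lesssim R^3$ when $\alpha p>3$. Thus (A1) gives

$$
M_2\lesssim1+R^{-3/2+3/p}M_0. \tag{A7}
$$

Equations (A5)–(A7) imply $M_0\le CR^{3/p-\alpha}M_0+C_R$. Taking $p>3/\alpha$ and then $R$ large proves (A3). Smaller $p$ follow by Hölder's inequality.

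### 3. The long-wavelength limit

We use the classical corrector construction [21]. Let $\gamma=i\iota_{\mathbf q}\psi_0$, where $\psi_0$ is a constant vector. Choose a stationary $\phi$ whose unscaled gradient approximates $\Psi\gamma-\hat\gamma$ within $\delta$ in mean square. The trial field $\tilde u=e^{i\mathbf q\cdot x}(\psi_0+\varepsilon\phi)$ satisfies

$$
D\tilde u=e^{i\mathbf q\cdot x}\big(\Psi\gamma+O(\delta)+O_\delta(\varepsilon)\big).
$$

Inserting it in Eq. (3) and letting $\varepsilon$ and then $\delta$ tend to zero gives $h(\mathbf q)\ge c_0q^2$.

Force balance implies $D^\dagger(e^{i\mathbf q\cdot x}a\Psi\gamma)=e^{i\mathbf q\cdot x}(J+O(\varepsilon))$, where

$$
J(x)=-i\sum_b(\mathbf q\cdot b)\,(a\Psi\gamma)_b(x-\varepsilon b),\qquad\mathbb EJ=h(\mathbf q)\psi_0 .
$$

By ergodicity, $J-\mathbb EJ$ can be approximated in mean square by unscaled divergences of stationary fields. Each of these, multiplied by $e^{i\mathbf q\cdot x}$, is $O(\varepsilon)$ in the norm dual to $[u]_2+[Du]_2$.

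Choose $\psi_0=(h+\mu\chi^2-z)^{-1}\mathbf e$. Then $L\tilde u-e^{i\mathbf q\cdot x}\mathbf e$ has dual norm $O(\delta)+o(1)$. By coercivity, $\tilde u$ approximates $L^{-1}e^{i\mathbf q\cdot x}\mathbf e$, together with its gradient, to the same accuracy. The convergence is uniform for bounded $\mathbf q$ and $z$, because only linear combinations of finitely many fixed fields occur.

This proves $\bar T\to T_0$. Derivatives converge by interpolation in $\mathbf q$ and by analyticity in $z$. Fatou's lemma and (A3) show that $\Psi$ has all moments. Integrating over $\mathbf q$ and interpolating with (A3), we obtain

$$
[U(x,y)-\Psi(x)U_0(x-y)]_p\le o(1)\langle x-y\rangle^{-m}. \tag{A8}
$$

Since $L^T=L$, the resolvent identity reads

$$
T-T^s=-\mu\,U^T(a-a^s)U^s=-\mu\,(U^s)^T(a-a^s)U. \tag{A9}
$$

Equation (8) follows from (A8), (A9) and Hölder's inequality.

## Appendix B: The frequency shell

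For $E\in I$, let $d(\mathbf q)$ be the smallest singular value of the Hermitian matrix $B(\mathbf q)=1-\bar T(\mathbf q,E)$. We show that if $f$ has Fourier support in $q\le2q_c$, then for every $\delta>0$

$$
\|f\|_4\le C_\delta\,\varepsilon^{-11/16-\delta}\,\|(d+\varepsilon^3)^{1/2}f\|_2. \tag{B1}
$$

Here $d$ acts as a Fourier multiplier. No assumption on the curvature or the crossings of the acoustic branches is needed.

Let $S_\tau=\{q\le2q_c:\ d<\tau\}$. The matrix $B$ converges smoothly to $(h-E)(h+\mu\chi^2-E)^{-1}$. For small $\tau$, the set $S_\tau$ therefore lies in a fixed annulus $0<q_0\le q\le q_c/2$. Near this annulus the radial derivative of $B$ is uniformly positive definite.

Cover the annulus by finitely many small balls. In each ball, the ordered eigenvalues of $B$ increase at a rate bounded below along one fixed direction. Consequently,

$$
|S_\tau|\lesssim\tau,\qquad|S_\tau\cap\{|\mathbf q-\mathbf q'|\le\rho\}|\lesssim\tau\rho^2. \tag{B2}
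$$

Every line meets $S_\tau$ in length $O(\tau^{1/6})$. Indeed, the real function $\det[B(h+\mu-E)]$ is $O(\tau)$ on $S_\tau$. For $q\le q_c$, its sixth derivative along a unit vector $\boldsymbol\xi$ converges to $6!\det h(\boldsymbol\xi)\ge6!\,c_0^3$. The one-dimensional sublevel estimate gives the claim.

Now let $\tau\ge\varepsilon^3$ be small. By Jackson's theorem, $B$ can be approximated within $\varepsilon^3$ on $q\le q_c$ by a Hermitian matrix polynomial $\tilde B$ of degree $n_0\le\varepsilon^{-\delta}$. Let $S$ be the part of this ball where $\tilde B$ has an eigenvalue in $(-2\tau,2\tau)$. Then $S_\tau\subset S\subset S_{3\tau}$, and $\partial S$ lies in the zero set of $\det(\tilde B^2-4\tau^2)$. We claim that the kernel $\mathcal K$ of the multiplier $1_S$ satisfies

$$
|\mathcal K(x)|\lesssim\min\big(\tau,\ n_0^2\,\tau^{1/6}/|x|\big). \tag{B3}
$$

The first bound follows from (B2). The proof of the second is in the spirit of the stationary set method [22].

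Choose coordinates $(q_1,q_2,q_3)$ with the third axis along $x$, and fix a plane of constant $q_2$ that meets $S$. The determinant restricts to a nonzero polynomial on this plane, since it does not vanish near $q=q_c$. Remove repeated factors and factors that depend only on $q_3$. Call the result $P(q_1,q_3)$.

Outside $O(n_0^2)$ exceptional values of $q_3$, the real roots of $P$ in $q_1$ depend analytically on $q_3$. Between exceptional values, the length $l(q_3)$ of the section of $S$ is a fixed sum of gaps between consecutive roots. Each such gap is $O(\tau^{1/6})$.

The polynomials $P(q_1,q_3)$ and $P(q_1+y,q_3)$ are coprime for all but finitely many $y$. Otherwise some factor would be invariant under a nonzero shift of $q_1$, and so would not depend on $q_1$. By Bézout's theorem, the gaps take almost every value $y$ at most $O(n_0^2)$ times in total. Their total variation is the integral of this count over $y$, and is therefore $O(n_0^2\tau^{1/6})$. The jumps of $l$ at exceptional values obey the same bound. One integration by parts in $q_3$, followed by integration over $q_2$, proves (B3).

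Split $\mathcal K$ smoothly at $|x|\sim R=\tau^{-11/12}$. By (B2) and (B3), the inner part has $L^1\to L^\infty$ norm $O(\tau)$ and $L^2\to L^2$ norm $O(\tau R)$. For the outer part these norms are $O(n_0^2\tau^{1/6}/R)$ and $O(1)$. Interpolation gives

$$
\|1_{S_\tau}\|_{2\to4}^2\le\|1_S\|_{4/3\to4}\lesssim n_0\,\tau^{13/24}.
$$

We decompose $f$ according to the dyadic size $\tau$ of $d+\varepsilon^3$, and use Bernstein's inequality where $d$ is of order one. The resulting sum of $\tau^{13/48-1/2}$ is $O(\varepsilon^{-11/16})$. This proves (B1).

## Appendix C: Self-averaging of the local propagator

We follow the strategy that Black, Drogin and Hernández developed for the weakly disordered Anderson model [23]. Matrix concentration gives an $L^4$ bound on a column of the resolvent, and that bound gives concentration of its entries.

Write $X\prec Y$ if $[X]_p\le C_{p,\delta}\,\varepsilon^{-\delta}Y$ for all $p$ and all $\delta>0$. Uniform bounds of this type survive taking a maximum over $\varepsilon^{-O(1)}$ variables.

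The proof of (A2) also applies to $G$, with $\alpha=0$, with $\beta$ a small multiple of $\eta$, and with an extra factor $1/\eta$. Thus the columns of $F$ and $DG\chi$ decay rapidly beyond a distance $1/\eta\le\varepsilon^{-3}$. We may restrict them to a ball $\mathcal O$ of radius $\varepsilon^{-4}$, with an error smaller than any power of $\varepsilon$.

### 1. An operator bound

Fix $\delta>0$ and set

$$
\eta_0=\varepsilon^{-\delta}\eta,\qquad\Lambda=(d+\eta_0)^{-1/2},\qquad W=T-\bar T,\qquad X=\Lambda1_{\mathcal O}W1_{\mathcal O}\Lambda .
$$

The operator $X$ acts in a deterministic space of dimension $O(\varepsilon^{-15})$. By (B2),

$$
\int_{q\le2q_c}\Lambda^2\,d^3q\lesssim|\ln\varepsilon|,\qquad\|\Lambda g\|_2^2\lesssim\|g\|_2^2+|\ln\varepsilon|\,\|g\|_1^2. \tag{C1}
$$

Let $P_s$ restrict a field to the sites within $r_0\varepsilon$ of $s$. Using (A3) and (C1) in the Hilbert–Schmidt norm gives $\sup_s\|\Lambda1_{\mathcal O}(U^s)^TP_s\|^2\prec\varepsilon^3$. We also have $\sum_sP_s\lesssim1$, $\|U\|\lesssim1$ and $\|\Lambda\|^2\le1/\eta_0$. Therefore (A9) gives

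$$
\Big\|\sum_s(X-X^s)^\dagger(X-X^s)\Big\|\prec\frac{\varepsilon^3}{\eta_0}\le\varepsilon^\delta .
$$

The other form of (A9) gives the same bound for the opposite ordering. By (A1), $\|X\|\le1/2$ outside an event of probability smaller than any power of $\varepsilon$.

### 2. A column of the propagator

Let $f=F(\cdot,0)\mathbf e$ and $\mathcal N=\|\Lambda^{-1}f\|_2$. Since $G^\dagger G=\mathrm{Im}\,G/\eta$,

$$
F^\dagger F\le\mu\,\mathrm{Im}\,F/\eta. \tag{C2}
$$

Together with (C1), this gives $\eta\|f\|_2^2\lesssim|f(0)|\lesssim|\ln\varepsilon|^{1/2}\mathcal N$.

We have $(1-T)f=T(\cdot,0)\mathbf e$ and $\bar T(z)-\bar T(E)=O(\eta)$. When $\|X\|\le1/2$, it follows that

$$
\mathcal N\le\|\Lambda Bf\|_2+\eta_0^{1/2}\|f\|_2\le\tfrac12\mathcal N+C|\ln\varepsilon|^{1/2}+C\eta_0^{1/2}\|f\|_2 .
$$

Hence $\mathcal N\lesssim\varepsilon^{-\delta}|\ln\varepsilon|^{1/2}$. On the exceptional event we use $\|f\|_2\lesssim1/\eta$. Since $\delta$ is arbitrary, (B1) gives $\|f\|_4\prec\varepsilon^{-11/16}$.

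Now use $DG\chi=U+UF$, Eq. (A3), Young's inequality and stationarity. For every $y$ they give

$$
\|(DG\chi)(\cdot,y)\|_4\prec\varepsilon^{-11/16}. \tag{C3}
$$

### 3. Resampling one site

The resolvent identity gives

$$
F-F^s=-\mu(DG\chi)^T(a-a^s)DG^s\chi,\qquad DG^s\chi=DG\chi+DG^sD^\dagger(a-a^s)DG\chi .
$$

Furthermore, $DGD^\dagger=DL^{-1}D^\dagger+\mu U\mathcal GU^T$. By (A3),

$$
\|P_sDGD^\dagger P_s\|\prec1+\varepsilon^3/\eta\le2,
$$

and the same holds for $G^s$. We can therefore bound $DG^s\chi$ near $s$ by $DG\chi$ near $s$, at the cost of a factor $\prec1$. Each difference $(F-F^s)(x,y)$ carries one volume element $\varepsilon^3$. The Cauchy–Schwarz inequality and (C3) then yield

$$
\sum_s|(F-F^s)(x,y)|^2\prec\varepsilon^3\big(\varepsilon^{-11/16}\big)^4=\varepsilon^{1/4}.
$$

By (A1), $F(x,y)-\bar F(x,y)\prec\varepsilon^{1/8}$. This proves Eq. (9).

## Appendix D: Derivation of Eq. (10)

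### 1. Closing the averaged equation

We have the martingale expansion $W=\sum_s\mathbb E_s(T-T^s)$. Its $s$th term has zero average over $\zeta_s$, whereas $\mathcal G^s$ does not depend on $\zeta_s$. Using $\mathcal G-\mathcal G^s=\mathcal G^s(T-T^s)\mathcal G$, we obtain the exact identity

$$
(1-\bar T)\bar{\mathcal G}=1+\mathbb E(Y\mathcal G),\qquad Y=\sum_s\big[\mathbb E_s(T-T^s)\big]\,\mathcal G^s\,(T-T^s). \tag{D1}
$$

Let $\Phi=\sup_x\langle x\rangle^{-3}|\bar F(x,0)|$. For now we assume that $\Phi$ is bounded by a fixed constant. We remove this assumption in part 3.

By Eq. (9), we can replace $\mathcal G^s$ by $\bar{\mathcal G}$ in the kernel of $Y$. We apply Eq. (8) to the other two factors. Up to an error $o(\varepsilon^3)\langle x-y\rangle^{-m}$ in mean square, this gives

$$
Y(x,y)\simeq\mu\varepsilon^6\sum_sU_0(s-x)^T\hat Z_s\bar KZ_s\,U_0(s-y),\qquad\bar K=\mu\,(U_0\bar{\mathcal G}U_0^T)(0,0).
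$$

The matrix $\bar K$ is deterministic and bounded. The stationary field $\hat Z_s\otimes Z_s$ does not depend on $\varepsilon$ or $z$. Its weights are uniformly smooth and rapidly decaying on the scale of $1/\varepsilon$ lattice spacings. The mean ergodic theorem therefore replaces $\hat Z_s\bar KZ_s$ by its average $Q[\bar K]$, with an error of the same form.

Let $\bar\Sigma$ be given by Eq. (11) with $\bar K$ in place of $K$. We have shown that

$$
[Y(x,y)-\varepsilon^3\bar\Sigma(x,y)]_2\le o(\varepsilon^3)\langle x-y\rangle^{-m}.
$$

By (C2) and stationarity, $\mathcal G$ applied to a unit plane wave has mean square $\lesssim1+|\bar F(\mathbf q)|/\eta$ at every site. Thus (D1) and the Cauchy–Schwarz inequality give

$$
g\,\bar{\mathcal G}=1+\mathcal R,\qquad g=1-\bar T-\varepsilon^3\bar\Sigma,\qquad|\mathcal R(\mathbf q)|\le o(\varepsilon^3)\big(1+|\bar F(\mathbf q)|/\eta\big)^{1/2}. \tag{D2}
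$$

Since $|\bar F(\mathbf q)|\le\mu/\eta$, we have $\mathcal R=o(1)$. Hence $g$ is invertible and $|g^{-1}|\lesssim1/\eta$. Since also $g=B+O(\eta)$, both $g^{-1}$ and $\bar{\mathcal G}$ are $O(1/(d+\eta))$. Substituting this bound back into (D2) and using (B2), we find

$$
\int|\bar{\mathcal G}-g^{-1}|\,d^3q\le o(1)\,\eta^{1/2}\int_{q\le2q_c}(d+\eta)^{-3/2}d^3q=o(1). \tag{D3}
$$

### 2. Integration across the shell

The symbol $g$ converges smoothly to $g_0=1-T_0$. Away from the annulus of Appendix B, their inverses converge uniformly.

Near the annulus we have $\mathrm{Im}\,\bar T\ge c\eta$. This holds for $T_0$, and the difference $\bar T-T_0$ is Hermitian at $\eta=0$ and has $z$-derivative $o(1)$. We also have $\mathrm{Im}\,\bar\Sigma\ge-C\eta$. Indeed, $\mathrm{Im}\,\bar{\mathcal G}\ge0$, the map $Q$ preserves positivity, and the kernel $U_0$ is real up to $O(\eta)$. Therefore $\mathrm{Im}\,g\le0$.

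Let a prime denote the derivative with respect to $r=|\mathbf q|$. Near the annulus $g_0'=(2\mu/r)\,h\,(h+\mu-z)^{-2}$. Since $\mu-E\ge2$ and $\eta\le1$, we have $\mathrm{Re}\,g'\ge c>0$.

For small $y>0$ define

$$
g^{(y)}=g-iyg'-\tfrac12y^2g'' .
$$

Then $\mathrm{Im}\,g^{(y)}\le-cy/2$, so its inverse is $O(1/y)$. Moreover, $(\partial_y+i\partial_r)g^{(y)}=O(y^2)$.

Extend a test function $\varphi$, supported near the annulus, in the same way. Integration by parts gives

$$
\Big|\frac{d}{dy}\int\varphi^{(y)}(g^{(y)})^{-1}dr\Big|=\Big|\int(\partial_y+i\partial_r)\big[\varphi^{(y)}(g^{(y)})^{-1}\big]dr\Big|\lesssim\|\varphi\|_{C^3}.
$$

The same holds for $g_0$. At fixed $y>0$ the two integrals differ by $o(1)\|\varphi\|_{C^3}$. Letting first $\varepsilon$ and then $y$ tend to zero, we obtain

$$
\int\varphi\,(g^{-1}-g_0^{-1})\,dr=o(1)\|\varphi\|_{C^3},\qquad\Big|\int\varphi\,g_0^{-1}dr\Big|\lesssim\|\varphi\|_{C^3}. \tag{D4}
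$$

### 3. Removing the assumption on $\Phi$

Let $F_0(x)$ be the kernel of $g_0^{-1}-1$. We apply (D4) to a cutoff multiplied by $r^2e^{i\mathbf q\cdot x}$, integrate over directions, and use (D3). This gives

$$
|\bar F(x,0)-F_0(x)|\le o(1)\langle x\rangle^3,\qquad|F_0(x)|\le C_0\langle x\rangle^3. \tag{D5}
$$

The constant $C_0$ does not depend on the assumed bound for $\Phi$. Increase it so that $\Phi\le C_0$ at $\eta=1$, where $\|F\|\le\mu$.

For small $\varepsilon$, the inequality $\Phi\le C_0+2$ then implies $\Phi\le C_0+1$. Since $\Phi$ is continuous in $\eta$, the latter bound holds throughout $\varepsilon^3\le\eta\le1$.

Finally, (D5) gives $\bar K=K+o(1)$, because

$$
\mu\,u_0g_0^{-1}u_0=(h-z)^{-1}-(h+\mu\chi^2-z)^{-1}.
$$

As $\varepsilon^3\bar{\mathcal G}$ is bounded, we may replace $\bar\Sigma$ by $\Sigma$ in (D2). This proves Eq. (10).

## Appendix E: Periodic samples

The fields $\Psi_N$ have moments of all orders, bounded uniformly in $N$. To see this, rescale the sample to the unit torus and repeat (A4)–(A7) with $m=0$ and $u=\gamma x+\phi$. Now $Hu=0$, and stationarity gives $\mathbb EDu=\hat\gamma$. In the dual problem, replace $L$ by $H$ plus the projection on constants. Estimate (A2) holds for this operator because on the unit torus $\|u/(\varepsilon+|x-x_0|)\|_2\lesssim\|u\|_2+\|Du\|_2$.

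Next, return to the original lattice and take cubes whose boundaries recede from the origin. Any weak mean-square limit of $\Psi_N\gamma$ is stationary, curl free and force balanced, with mean $\hat\gamma$. By ergodicity it belongs to $\hat\gamma+\mathcal P$, so it equals $\Psi\gamma$. In particular,

$$
\mathbb E\,\gamma\cdot A^{(N)}\gamma=\mathbb E\,\hat\gamma\cdot a\Psi_N\gamma\longrightarrow\gamma\cdot A\gamma .
$$

Let $\phi$ be a stationary field that depends locally on $\zeta$. For large $N$, minimality and Eq. (3) give, at the origin,

$$
c_0\,\mathbb E|\Psi_N\gamma-\hat\gamma-D\phi|^2\le\mathbb E\,(\hat\gamma+D\phi)\cdot a(\hat\gamma+D\phi)-\mathbb E\,\gamma\cdot A^{(N)}\gamma .
$$

The limit of the right-hand side is arbitrarily small when $\hat\gamma+D\phi$ approximates $\Psi\gamma$. Hence $\Psi_N\to\Psi$ in mean square. By the moment bounds, the convergence holds in every $L^p$ with $p<\infty$.

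The right-hand side of Eq. (17) therefore converges to $Z_s$ in mean square. Its left-hand side is a real symmetric matrix, so $Z_s$ is one as well.

## References

1. R. C. Zeller and R. O. Pohl, Phys. Rev. B **4**, 2029 (1971).
2. L. Wang, L. Berthier, E. Flenner, P. Guan, and G. Szamel, Soft Matter **15**, 7018 (2019).
3. A. Moriel, G. Kapteijns, C. Rainone, J. Zylberg, E. Lerner, and E. Bouchbinder, J. Chem. Phys. **151**, 104503 (2019).
4. W. Schirmacher, Europhys. Lett. **73**, 892 (2006).
5. C. Ganter and W. Schirmacher, Phys. Rev. B **82**, 094205 (2010).
6. F. Vogel and M. Fuchs, Phys. Rev. Lett. **130**, 236101 (2023).
7. G. Szamel, "Self-consistent theory for sound propagation in a simple model of a disordered, harmonic solid," arXiv:2407.13039.
8. C. Caroli and A. Lemaître, Phys. Rev. Lett. **123**, 055501 (2019).
9. G. Szamel and E. Flenner, J. Chem. Phys. **156**, 144502 (2022); arXiv:2107.14254.
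10. E. Flenner and G. Szamel, Sci. Adv. **11**, eadu6097 (2025).
11. G. Szamel and E. Flenner, "Sound attenuation in glasses," arXiv:2505.04026.
12. G. Kapteijns, D. Richard, E. Bouchbinder, and E. Lerner, J. Chem. Phys. **154**, 081101 (2021).
13. J. Lukkarinen and H. Spohn, Arch. Ration. Mech. Anal. **183**, 93 (2007).
14. A. Benoit and A. Gloria, arXiv:1701.08600; M. Duerinckx, A. Gloria, and M. Ruf, arXiv:2303.07684.
15. J. Garnier, L. Giovangigli, Q. Goepfert, and P. Millien, "Scattered wavefield in the stochastic homogenization regime," arXiv:2309.07777.
16. A. Lemaître and C. Maloney, J. Stat. Phys. **123**, 415 (2006).
17. M. Duerinckx, A. Gloria, and F. Otto, Commun. Math. Phys. **377**, 259 (2020).
18. C. Caroli and A. Lemaître, J. Chem. Phys. **153**, 144502 (2020).
19. D. Paulin, L. Mackey, and J. A. Tropp, "Efron–Stein inequalities for random matrices," Ann. Probab. **44**, 3431 (2016).
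20. M. Josien and F. Otto, J. Funct. Anal. **283**, 109594 (2022).
21. G. C. Papanicolaou and S. R. S. Varadhan, in *Random Fields*, Colloq. Math. Soc. János Bolyai **27**, 835 (1981).
22. S. Basu, S. Guo, R. Zhang, and P. Zorin-Kranich, "A stationary set method for estimating oscillatory integrals," arXiv:2103.08844.
23. A. Black, R. Drogin, and F. Hernández, "Self-consistent equations and quantum diffusion for the Anderson model," arXiv:2506.06468.
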